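\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}
      {\medskip\noindent{\bf Proof:}\hspace{1mm}}
      {\hfill$\Box$\medskip}
\newenvironment{proofof}[1]
      {\medskip\noindent{\bf Proof of #1:}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\newcommand{\ent}{\mathbf{H}}

\title{Removal lemmas with towers of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the graph removal lemma holds with a tower of bounded height for every sufficiently sparse graph. This includes all planar graphs of girth at least $26$ and all graphs of girth at least $6$ with maximum average degree less than $15/7$. If each edge of an arbitrary graph is replaced by a path of length at least six, then three exponentials suffice. The proof uses no regularity lemma. It combines a protocol from communication complexity with an entropy inequality.
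\end{abstract}

\section{Introduction}

The graph removal lemma says that a graph with few copies of a fixed graph $H$ can be made $H$-free by deleting few edges. Although it is one of the basic tools of extremal combinatorics, its quantitative behavior is poorly understood. When $H$ is not bipartite, the best bound in the literature is a tower of exponentials whose height tends to infinity as the proportion of deleted edges tends to zero.

Conlon, Fox and Sudakov~\cite{CFS} proved a double-exponential bound for a Ramsey-type weakening of the triangle case and drew attention to the problem of bounding the height of the tower in the triangle removal lemma itself. Here we solve the corresponding problem for all sufficiently sparse graphs $H$. Our method does not reach the triangle or the five-cycle, and these cases remain open.

In Section~\ref{sec:sparse}, we state our removal lemmas and reduce them to a theorem about paths: in any dense family of edge-disjoint paths of length six, the two ends of some path are joined by very many paths of that length. In Section~\ref{sec:paths}, we prove this theorem with a triple-exponential bound. In Section~\ref{sec:groups}, we apply it to products in finite groups.

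Logarithms are taken to base $2$. The towers $T_i$ are defined by $T_0(x)=x$ and $T_{i+1}(x)=2^{T_i(x)}$. We always assume that $0<\epsilon\leq 1$, and our numerical constants are chosen for convenience.

\section{Removal lemmas for sparse graphs} \label{sec:sparse}

For a graph $H$ on $h$ vertices, let $\delta(H,\epsilon)$ be the largest $\delta\leq 1$ such that every $n$-vertex graph with fewer than $\delta n^h$ copies of $H$ can be made $H$-free by deleting at most $\epsilon n^2$ edges. The removal lemma is the statement that $\delta(H,\epsilon)>0$. It was proved for triangles by Ruzsa and Szemer\'edi~\cite{RS} and later extended to all graphs~\cite{EFR,ADLRY}. These proofs use the regularity lemma, where, as Gowers~\cite{Go} showed, a tower of polynomial height cannot be avoided. Fox~\cite{Fo} found an argument which bounds $1/\delta(H,\epsilon)$ by a tower of height logarithmic in $1/\epsilon$, and Moshkovitz and Shapira~\cite{MS} gave a second proof of this estimate. We refer to~\cite{CF,GS} for surveys and to~\cite{LFZ} for a recent account of the known bounds.

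Alon~\cite{Al} proved that $1/\delta(H,\epsilon)$ is polynomial in $1/\epsilon$ exactly when $H$ is bipartite. Gishboliner, Shapira and Wigderson~\cite{GSW} obtained polynomial bounds for an asymmetric variant, where one starts from many edge-disjoint copies of an odd cycle and counts copies of a longer odd cycle. For the removal lemma itself, however, we know of no published bound of constant tower height for any non-bipartite graph. Our first theorem gives such a bound for all long subdivisions, whatever the underlying graph.

\begin{theorem} \label{thm:subdivision}
Let $H$ be obtained from a multigraph, with loops allowed, by replacing each edge with a path of length at least six. Then there is a constant $C=C(H)$ such that
$$1/\delta(H,\epsilon)\leq 2^{2^{2^{C/\epsilon}}}.$$
\end{theorem}

The lengths of the paths need not be equal. To state the general result, define an {\it ear} of a graph to be a path or cycle $u_0u_1\dots u_6$ of length six (so $u_0=u_6$ is allowed) whose {\it inner vertices} $u_1,\dots,u_5$ have degree two in the graph. A collection of ears is {\it independent} if no inner vertex of one of them lies on another. Consider the following two operations:
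\begin{itemize}
\item[(a)] delete a vertex of degree at most one;
\item[(b)] delete all the inner vertices of an independent collection of ears.
\end{itemize}
We say that $H$ has {\it depth at most $t$} if all its vertices can be deleted by a sequence of such operations, at most $t$ of which are of type (b). Graphs which can be dismantled in essentially this way are known as path-degenerate graphs (see, for example,~\cite{GGH}).

\begin{theorem} \label{thm:depth}
If $H$ has depth at most $t$, then there is a constant $C=C(H)$ such that
$$1/\delta(H,\epsilon)\leq T_{3t}\big((2/\epsilon)^C\big).$$
\end{theorem}

This applies to the usual classes of sparse graphs once short cycles are excluded.

\begin{corollary} \label{cor:classes}
In each of the following cases, $1/\delta(H,\epsilon)\leq T_s(2/\epsilon)$ for some $s$ depending only on $H$:
\begin{itemize}
\item[(i)] $H$ has girth at least $6$ and each of its subgraphs has average degree less than $15/7$;
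\item[(ii)] $H$ is planar and has girth at least $26$;
\item[(iii)] $H$ has no $K_r$-minor and its girth is sufficiently large in terms of $r$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:depth}, it is enough to find an ear in every connected subgraph $F$ of $H$ with minimum degree at least two. This is clear if $F$ is a cycle. Otherwise, $F$ is a subdivision of a multigraph $F'$ with minimum degree at least three. Suppose that $F$ has no ear, so that every edge of $F'$ corresponds to a path of length at most five. Then
$$e(F)-v(F)=e(F')-v(F')\geq e(F')/3\geq e(F)/15,$$
so $F$ has average degree at least $15/7$, contradicting (i). If $F'$ is planar, Euler's formula gives a cycle of length at most $5$ in $F'$ and hence one of length at most $25$ in $F$, contradicting (ii). For (iii), we use Thomassen's theorem~\cite{Th} that every graph with minimum degree at least three and sufficiently large girth has a $K_r$-minor.
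\end{proof}

The main work lies in the next statement, which is proved in Section~\ref{sec:paths}. Note that it assumes nothing about how the two ends of the paths are related. This is what allows an ear to be attached to an arbitrary graph.

\begin{theorem} \label{thm:paths}
Let $V$ be a set of size $n$ and let $(v_0^i,\dots,v_6^i)$, $i\in I$, be at least $\epsilon n^2$ sequences of elements of $V$. Suppose that, for each $1\leq s\leq 6$, the pairs $(v_{s-1}^i,v_s^i)$ with $i\in I$ are distinct and write $E_s$ for the set of these pairs. Then, for some $i\in I$, there are at least $n^5/T_3(210/\epsilon)$ sequences $(x_0,\dots,x_6)$ with $x_0=v_0^i$, $x_6=v_6^i$ and $(x_{s-1},x_s)\in E_s$ for all $s$.
\end{theorem}

One consequence is an efficient substitute for the cleaning step of the regularity method.

\begin{corollary} \label{cor:clean}
From every $n$-vertex graph $G$, one can delete at most $\epsilon n^2$ edges so that any two vertices which are still joined by a walk of length six are joined by at least $n^5/T_3(1260/\epsilon)$ such walks in $G$.
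\end{corollary}

\begin{proof}
Among the walks of length six whose ends are joined by fewer than the stated number of walks, take a maximal edge-disjoint family. By Theorem~\ref{thm:paths}, it has fewer than $\epsilon n^2/6$ members. Delete their edges.
\end{proof}

To deduce the removal lemmas, we use a formulation suited to induction. An {\it $H$-packing} in a set $V$ of size $n$ is a family $(\phi_i)_{i\in I}$ of maps from $V(H)$ to $V$ such that, for each edge $uv$, the pairs $(\phi_i(u),\phi_i(v))$ are distinct and, for each vertex $u$, no element of $V$ equals $\phi_i(u)$ for more than $n$ indices $i$. The second condition follows from the first unless $u$ is isolated. The {\it density} of the packing is $|I|/n^2$.

A map $\psi:V(H)\to V$ is {\it compatible} with the packing if its restriction to each vertex, and to each edge, agrees with the restriction of some $\phi_i$. Let $\rho_H(\epsilon)$ be the infimum, over all $n$ and all $H$-packings of density at least $\epsilon$, of the proportion of maps which are compatible. If $H$ has no vertices, we set $\rho_H(\epsilon)=1$. Finally, for $S\subset V(H)$, we say that $\theta:S\to V$ {\it fits} the index $i$ if the map equal to $\theta$ on $S$ and to $\phi_i$ elsewhere is compatible.

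\begin{lemma} \label{lem:fit}
Consider an $H$-packing of density at least $\epsilon$ and a set $S\subset V(H)$. If a uniformly random map $\theta:S\to V$ fits an independent uniformly random index with probability at least $\beta>0$, then the proportion of compatible maps is at least $\frac{\beta}{2}\rho_{H-S}(\beta\epsilon/2)$.
\end{lemma}

\begin{proof}
Let $I_\theta$ be the set of indices which $\theta$ fits. At least a $\beta/2$ proportion of the maps $\theta$ satisfy $|I_\theta|\geq\beta|I|/2$. Fix one of them. The restrictions of the maps $\phi_i$ with $i\in I_\theta$ form an $(H-S)$-packing of density at least $\beta\epsilon/2$. It suffices to show that if $\psi$ is compatible with this packing, then $\theta\cup\psi$ is compatible with the original one. The conditions inside $H-S$ are immediate and those inside $S$ hold because $I_\theta$ is nonempty. If $uv$ is an edge with $u\in S$ and $v\notin S$, then $\psi(v)=\phi_i(v)$ for some $i\in I_\theta$, so the condition for $uv$ holds because $\theta$ fits $i$.
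\end{proof}

\begin{lemma} \label{lem:operations}
If $H'$ is obtained from $H$ by operation (a), then $\rho_H(\epsilon)\geq\frac{\epsilon}{2}\rho_{H'}(\epsilon^2/2)$. If $H'$ is obtained from $H$ by applying operation (b) to $r\geq 1$ ears, then
$$\rho_H(\epsilon)\geq\frac{\gamma^r}{4}\rho_{H'}(\gamma^r\epsilon/4),\qquad\text{where }\gamma=1/T_3(420r/\epsilon).$$
\end{lemma}

\begin{proof}
Fix an $H$-packing of density at least $\epsilon$ and let $S$ be the deleted set. Suppose first that $S=\{u\}$. If $u$ is isolated, then $\phi_j(u)$ takes at least $\epsilon n$ values and each of them fits every index. If $u$ has a single neighbor $v$, then the number of values which fit $i$ is the number of $j$ with $\phi_j(v)=\phi_i(v)$. By convexity, the average of this number over $i$ is at least $|I|/n\geq\epsilon n$. In both cases, Lemma~\ref{lem:fit} applies with $\beta=\epsilon$.

Now consider operation (b). Call an index {\it poor} for an ear if fewer than $\gamma n^5$ maps on the inner vertices of that ear fit it. Fewer than $\epsilon n^2/(2r)$ indices are poor for any given ear $u_0\dots u_6$, since otherwise their sequences $(\phi_i(u_0),\dots,\phi_i(u_6))$ would contradict Theorem~\ref{thm:paths}. Hence, at least half of the indices are poor for none of the ears. As the ears are independent, their ends lie outside $S$ and every edge meeting $S$ belongs to exactly one of them. Maps on the separate ears which fit an index therefore combine to a map on $S$ which fits it, and Lemma~\ref{lem:fit} applies with $\beta=\gamma^r/2$.
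\end{proof}

\begin{proofof}{Theorems~\ref{thm:subdivision} and~\ref{thm:depth}}
By Lemma~\ref{lem:operations}, operation (a) changes the parameters polynomially and operation (b) costs three exponentials. Induction on the number of operations shows that $1/\rho_H(\epsilon)\leq T_{3t}((2/\epsilon)^C)$ for some $C=C(H)$ whenever $H$ has depth at most $t$. In particular, the bound is polynomial for forests. If $H$ is as in Theorem~\ref{thm:subdivision}, choose one ear inside each of its paths. These ears are independent and deleting their inner vertices leaves a forest, so a single application of the second part of Lemma~\ref{lem:operations} gives $1/\rho_H(\epsilon)\leq T_3(C/\epsilon)$.

It remains to compare $\delta$ with $\rho$. Isolated vertices of $H$ only affect the constants, so we assume there are none. If an $n$-vertex graph $G$ cannot be made $H$-free by deleting at most $\epsilon n^2$ edges, then it contains at least $\epsilon n^2/e(H)$ edge-disjoint copies of $H$. View them as maps $\phi_i$. A random partition of $V(G)$ shows that there are disjoint sets $V_u$, $u\in V(H)$, such that at least an $h^{-h}$ proportion of these maps satisfy $\phi_i(u)\in V_u$ for all $u$. These maps form an $H$-packing, and every map compatible with it is an embedding of $H$ in $G$. Therefore,
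$$\delta(H,\epsilon)\geq\frac{1}{h!}\,\rho_H\left(\frac{\epsilon}{h^he(H)}\right),$$
which proves both theorems.
\end{proofof}

\section{Edge-disjoint paths of length six} \label{sec:paths}

Proofs of the removal lemma usually refine a vertex partition again and again, with an exponential loss at each step. We will instead follow the distribution of codegrees. Assuming that Theorem~\ref{thm:paths} fails, we show that, for each $k$ in a long range, there are $\Omega(\epsilon n^2)$ pairs of vertices whose codegree lies between $2^{-k^3}n$ and $2^{-k}n$. There is only room for $O(1/\epsilon)$ disjoint sets of this size, and passing from one set to the next merely cubes $k$.

Given a set $V$ of size $n$ and sets $E_1,E_2,\ldots\subset V\times V$, an {\it $(s,t)$-walk} is a sequence $(x_s,\dots,x_t)$ with $(x_{r-1},x_r)\in E_r$ for all $s<r\leq t$. We write $w_{st}(x,y)$ for the number of $(s,t)$-walks from $x$ to $y$ divided by $n^{t-s-1}$. Thus, $0\leq w_{st}\leq 1$ and $w_{s,s+2}$ is a normalized codegree.

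We need two lemmas. A {\it rectangle} in $A\times B$ is a set $A'\times B'$ with $A'\subset A$ and $B'\subset B$. The elements of $A'$ are its rows and those of $B'$ are its columns. The first lemma is the argument of Aho, Ullman and Yannakakis~\cite{AUY} (see also~\cite{Ya}) which turns nondeterministic protocols for a function and its complement into a deterministic protocol. We include the proof for completeness.

\begin{lemma} \label{lem:AUY}
Let $R_1,\dots,R_m,S_1,\dots,S_m$ be rectangles in $A\times B$ such that $R_p\cap S_q=\emptyset$ for all $p$ and $q$. Then $A\times B$ can be partitioned into at most $(m+1)^{1+\log m}$ rectangles, each of which is disjoint from all the $R_p$ or from all the $S_q$.
\end{lemma}

\begin{proof}
We show by induction on $d$ that any rectangle $Q$ meeting fewer than $2^d$ of the $S_q$ has such a partition with at most $(m+1)^d$ parts. The case $d=0$ is trivial. For $d\geq 1$, let $\mathcal{S}$ be the family of those $S_q$ which meet $Q$. Two disjoint rectangles have no common row or no common column. Say that $R_p$ has row type if it shares no row with at least half of the members of $\mathcal{S}$. Otherwise, it shares no column with at least half of them and we say that it has column type.

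Starting from $Q$, consider $R_1,\dots,R_m$ in turn. If $R_p$ has row type, cut off from the current rectangle all rows belonging to $R_p$, and if it has column type, cut off all columns belonging to $R_p$. Each of the $m$ pieces cut off is a rectangle meeting at most half of the members of $\mathcal{S}$, so the induction hypothesis applies to it. The rectangle left at the end meets no $R_p$. This gives at most $m(m+1)^{d-1}+1\leq(m+1)^d$ parts.
\end{proof}

The second lemma produces the pairs of intermediate codegree. Its essential feature is that the number of pairs depends only on $L$, and not on $k$ or $K$. We write $\ent$ for Shannon entropy. The proof resamples random variables conditionally independently, a device familiar from work on information inequalities and homomorphism counting~\cite{ZY,KR}.

\begin{lemma} \label{lem:entropy}
Let $k,K,L\geq 1$ satisfy $L2^{-k}+K/k^3\leq 1/\log(4L)$. Suppose that there is a random $(0,3)$-walk $(x,a,b,y)$ such that
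\begin{itemize}
\item[(i)] $w_{03}(x,y)\leq 2^{-3k}$ with probability one;
\item[(ii)] neither $(x,a)$ nor $(b,y)$ takes any value with probability greater than $L/n^2$;
\item[(iii)] $\ent(x,a,b,y)\geq 4\log n-K$.
\end{itemize}
Then one of $w_{02}$ and $w_{13}$ takes a value in $[2^{-k^3},2^{-k})$ on at least $n^2/(4L)$ pairs.
\end{lemma}

\begin{proof}
The distributions on $(0,3)$-walks satisfying (i) and (ii) form a compact set, so we may assume that ours has the largest entropy among them. Keep $x,b,y$ and resample $a$ from its conditional distribution given $(x,b)$. This preserves the distributions of $(x,a,b)$ and $(x,b,y)$, so the result is a random walk satisfying (i) and (ii). Its entropy is $\ent(x,b,y)+\ent(a\mid x,b)$. By maximality,
$$\ent(x,b)\geq\ent(x,a,b)+\ent(x,b,y)-\ent(x,a,b,y).$$
Resampling $b$ given $(a,y)$ shows in the same way that
$$\ent(a,y)\geq\ent(a,b,y)+\ent(x,a,y)-\ent(x,a,b,y).$$
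On the other hand, submodularity gives
\begin{align*}
\ent(x,a,b)+\ent(x,a,y)-\ent(x,a,b,y)&\geq\ent(x,a),\\
\ent(x,b,y)+\ent(a,b,y)-\ent(x,a,b,y)&\geq\ent(b,y).
\end{align*}
Combining these four inequalities and using (ii), we get
$$\ent(x,b)+\ent(a,y)\geq\ent(x,a)+\ent(b,y)\geq 2\log(n^2/L).$$
The hypotheses are unchanged if all walks are reversed, so we may assume that
\begin{equation} \label{eq:chord}
\ent(x,b)\geq\log(n^2/L).
\end{equation}

We now show that $w_{02}(x,b)$ usually lies in the required interval. By (iii),
$$4\log n-K\leq\ent(x,b,y)+\ent(a\mid x,b)\leq 3\log n+\mathbb{E}\log\big(n\,w_{02}(x,b)\big).$$
Thus, the nonnegative random variable $\log(1/w_{02}(x,b))$ has mean at most $K$, and Markov's inequality shows that $w_{02}(x,b)<2^{-k^3}$ with probability at most $K/k^3$.

Let $p$ be the probability that $w_{02}(x,b)\geq 2^{-k}$. We claim that $p\leq L2^{-k}$. Assume that $p>0$ and let $(x',b',y')$ have the distribution of $(x,b,y)$ conditioned on this event. Given this triple, choose $a'$ uniformly among the vertices for which $(x',a',b')$ is a $(0,2)$-walk. Then
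$$\ent(b',y')\geq\log(pn^2/L)\qquad\text{and}\qquad\ent(a'\mid x',b',y')\geq\log n-k.$$
In particular,
$$\ent(b'\mid a',y')=\ent(b',y')+\ent(a'\mid b',y')-\ent(a',y')\geq\log n-k+\log(p/L).$$
Given $(x',a',y')$, sample $b''$ from the conditional distribution of $b'$ given only $(a',y')$. Then $(x',a',b'',y')$ is a $(0,3)$-walk and, by (i), its ends are joined by at most $2^{-3k}n^2$ such walks. Hence,
$$2\log n-3k\geq\ent(a',b''\mid x',y')=\ent(a'\mid x',y')+\ent(b'\mid a',y')\geq 2\log n-2k+\log(p/L),$$
which proves the claim.

Let $D$ be the set of pairs on which $w_{02}$ lies in $[2^{-k^3},2^{-k})$ and let $q$ be the probability that $(x,b)\notin D$. We have shown that $q\leq 1/\log(4L)$, that is, $1-q\geq\log(2L)/\log(4L)$. Since
$$\ent(x,b)\leq 1+(1-q)\log|D|+q\log n^2,$$
inequality~(\ref{eq:chord}) gives $(1-q)\log(n^2/|D|)\leq\log(2L)$. Therefore, $|D|\geq n^2/(4L)$.
\end{proof}

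To combine the two lemmas, we split each path at its middle vertex. If there are few walks between the ends, then the rectangles associated with the two halves are almost disjoint. Lemma~\ref{lem:AUY} then lets us construct a random walk of the kind required by Lemma~\ref{lem:entropy} in one of the halves.

\begin{proposition} \label{prop:scale}
In the setting of Theorem~\ref{thm:paths}, let $k\geq 200\log(32/\epsilon)$ be an integer and suppose that $w_{06}(v_0^i,v_6^i)\leq 2^{-25k}$ for all $i\in I$. Then one of the functions $w_{02},w_{13},w_{35},w_{46}$ takes a value in $[2^{-k^3},2^{-k})$ on at least $\epsilon n^2/32$ pairs.
\end{proposition}

\begin{proof}
Put $\delta=2^{-25k}$ and $m=2^{4k}$. We will use that $k\geq 1000$ and $1/\epsilon\leq 2^{k/200}$. For $a,b,c,d\in V$, consider the following, possibly empty, rectangles in $I\times V$:
\begin{align*}
R(a,b)&=\{(i,y):(v_0^i,a,b,y)\text{ is a $(0,3)$-walk}\},\\
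S(c,d)&=\{(i,y):(y,c,d,v_6^i)\text{ is a $(3,6)$-walk}\}.
\end{align*}
For uniformly random $a,b,c,d$, the expected density of $R(a,b)\cap S(c,d)$ in $I\times V$ is the average of $w_{06}(v_0^i,v_6^i)$ over $i\in I$, which is at most $\delta$.

Choose $a_p,b_p,c_p,d_p\in V$ for $1\leq p\leq m$ uniformly and independently, and let $R_p=R(a_p,b_p)$ and $S_p=S(c_p,d_p)$. Let $F$ be the set of pairs $(x,y)$ such that $w_{03}(x,y)>2^{-3k}$ but none of the sequences $(x,a_p,b_p,y)$ is a $(0,3)$-walk. Define $F'$ in the same way using $w_{36}$ and the pairs $(c_p,d_p)$. Any given pair belongs to $F$ with probability at most $(1-2^{-3k})^m\leq e^{-2^k}$, and likewise for $F'$. By three applications of Markov's inequality, we can fix a choice such that
$$|F|,|F'|\leq 4e^{-2^k}n^2$$
and the densities of the $m^2$ rectangles $R_p\cap S_q$ sum to at most $4m^2\delta$.

Each nonempty rectangle $R_p\cap S_q$ then has at most $\eta|I|$ rows or at most $\eta n$ columns, where $\eta=2m\sqrt{\delta}$. Delete all its rows from $I\times V$ in the first case and all its columns in the second. In the rectangle which remains, every $R_p$ is disjoint from every $S_q$. Since each element of $V$ equals $v_3^i$ for at most $n$ indices, the number of $i$ for which the point $(i,v_3^i)$ has been deleted is at most
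$$m^2\eta(|I|+n^2)\leq\frac{4m^3\sqrt{\delta}}{\epsilon}|I|=\frac{4\cdot 2^{-k/2}}{\epsilon}|I|\leq\frac{|I|}{2}.$$

Apply Lemma~\ref{lem:AUY} to the remaining rectangle. The number of parts is at most $2^{(4k+1)^2}\leq M:=2^{25k^2}$. Reversing all the sequences interchanges the roles of the $R_p$ and the $S_q$. We may therefore assume that there is a set $J\subset I$ with $|J|\geq\epsilon n^2/4$ such that, for each $i\in J$, the point $(i,v_3^i)$ lies in a part disjoint from all the $R_p$. Divide $J$ into at most $M$ classes according to this part. If $i$ and $i'$ are in the same class, then their part, being a rectangle, also contains $(i,v_3^{i'})$. This point lies in no $R_p$, so
\begin{equation} \label{eq:class}
w_{03}(v_0^i,v_3^{i'})\leq 2^{-3k}\qquad\text{or}\qquad(v_0^i,v_3^{i'})\in F.
\end{equation}

We now construct the random walk. Pick $j\in J$ uniformly. From the class of $j$, pick $i$ uniformly subject to $v_1^i=v_1^j$ and, independently, pick $i'$ uniformly subject to $v_2^{i'}=v_2^j$. Then
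$$(x,a,b,y)=(v_0^i,v_1^j,v_2^j,v_3^{i'})$$
is a $(0,3)$-walk, whose three consecutive pairs determine $i$, $j$ and $i'$, respectively. Each of $i$ and $i'$ is obtained by resampling $j$ within its block of a partition of $J$, so each is uniformly distributed on $J$. Hence, neither $(x,a)$ nor $(b,y)$ takes any value with probability greater than $4/(\epsilon n^2)$.

Let $\tau=\epsilon/(64M)$ and call $j$ {\it light} if it leaves fewer than $\tau n$ choices for $i$ or fewer than $\tau n$ choices for $i'$. Each of the two partitions just mentioned has at most $Mn$ blocks, so there are at most $2M\tau n^2\leq|J|/8$ light indices. Any particular walk for which $j$ is not light has probability at most
$$\frac{1}{|J|\tau^2n^2}\leq\frac{2^{14}M^2}{\epsilon^3n^4}\leq\frac{2^{51k^2-1}}{n^4}.$$
At most $|F|n^2$ walks have their ends in $F$. Thus, the probability that $j$ is not light and $(x,y)\in F$ is at most $2^{51k^2+1}e^{-2^k}\leq 1/8$.

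Condition on the event that $j$ is not light and $(x,y)\notin F$, which has probability more than $1/2$. By~(\ref{eq:class}), the resulting random walk satisfies condition (i) of Lemma~\ref{lem:entropy}. It satisfies (ii) with $L=8/\epsilon$. It takes no value with probability greater than $2^{51k^2}/n^4$, so it also satisfies (iii) with $K=51k^2$. Finally, $k\geq 200\log(4L)$ implies that $L2^{-k}+K/k^3\leq 1/\log(4L)$. Lemma~\ref{lem:entropy} now gives the required $n^2/(4L)=\epsilon n^2/32$ pairs.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:paths}}
Let $N=\lfloor 128/\epsilon\rfloor$, $k_0=\lceil 200\log(32/\epsilon)\rceil$ and $k_{j+1}=k_j^3$. Suppose that $w_{06}(v_0^i,v_6^i)\leq 2^{-25k_N}$ for all $i\in I$. Then Proposition~\ref{prop:scale} applies with $k=k_j$ for each $0\leq j\leq N$. It gives at least $\epsilon n^2/32$ triples $(s,x,y)\in\{0,1,3,4\}\times V\times V$ with
$$2^{-k_{j+1}}\leq w_{s,s+2}(x,y)<2^{-k_j}.$$
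The sets of triples obtained for different $j$ are disjoint. This is impossible, as $(N+1)\epsilon n^2/32>4n^2$. Hence, $w_{06}(v_0^i,v_6^i)>2^{-25k_N}$ for some $i$. Since $k_N=k_0^{3^N}$ and $\log k_0\leq 12/\epsilon$, we have
$$\log\log(25k_N)\leq N\log 3+\log(2\log k_0)\leq 210/\epsilon,$$
so $2^{25k_N}\leq T_3(210/\epsilon)$, as required.
\end{proofof}

The length six arises because Lemma~\ref{lem:entropy} needs a walk with three edges, while Lemma~\ref{lem:AUY} does not let us choose the half in which that walk lies. A version of Theorem~\ref{thm:paths} for paths of length five would extend our results to the five-cycle, and one for paths of length three would settle the problem for triangles.

\section{Popular products in finite groups} \label{sec:groups}

Green~\cite{Gr} proved an arithmetic removal lemma for a single equation in an abelian group, and Kr\'al', Serra and Vena~\cite{KSV} extended it to all finite groups by reducing it to the removal of cycles. In $\mathbb{F}_p^n$ with $p$ fixed, polynomial bounds were obtained by Fox and Lov\'asz~\cite{FL} and by Fox, Lov\'asz and Sauermann~\cite{FLS}. For general groups, the bound coming from~\cite{Fo} is a tower of logarithmic height. Applying the reduction of~\cite{KSV} to Theorem~\ref{thm:paths} gives a triple-exponential bound for six-fold products, simultaneously for every value of the product.

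\begin{theorem} \label{thm:groups}
Let $A_1,\dots,A_6$ be subsets of a group $\Gamma$ of order $n$. Then there are sets $A_s'\subset A_s$ with $|A_s\setminus A_s'|\leq\epsilon n$ such that every element of $A_1'\cdots A_6'$ has at least $n^5/T_3(210/\epsilon)$ representations as $a_1\cdots a_6$ with $a_s\in A_s$.
\end{theorem}

\begin{proof}
Call a tuple in $A_1\times\dots\times A_6$ unpopular if its product has fewer than the stated number of representations. Take a maximal family of unpopular tuples, no two of which agree in any coordinate. If it has fewer than $\epsilon n$ members, we are done by deleting their entries. Otherwise, consider the sequences
$$(g,\ ga_1,\ ga_1a_2,\ \dots,\ ga_1\cdots a_6),$$
where $g\in\Gamma$ and $(a_1,\dots,a_6)$ is in the family. The $s$th consecutive pair determines $a_s$, hence the tuple, and then $g$, so Theorem~\ref{thm:paths} applies. Distinct $(0,6)$-walks from $g$ to $ga_1\cdots a_6$ give distinct representations of $a_1\cdots a_6$. Some tuple in the family is therefore not unpopular, a contradiction.
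\end{proof}

In the same way, for any $\ell\geq 6$, a family of $\epsilon n$ solutions to $a_1\cdots a_\ell=1$ with $a_s\in A_s$, no two agreeing in any coordinate, gives a $C_\ell$-packing of density $\epsilon$. Every compatible map gives a solution, and each solution arises at most $n$ times. The bound on $\rho_{C_\ell}$ from Section~\ref{sec:sparse} then yields at least $n^{\ell-1}/T_3(C/\epsilon)$ solutions, where $C$ depends only on $\ell$. Thus, three exponentials suffice in the arithmetic removal lemma for this equation in every finite group.

\end{document}
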